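\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\F}{\mathbb F_q}
\newcommand{\E}{\mathcal E}
\newcommand{\kk}{\Bbbk}

\title[Mixed norms and best constants for paraboloids]{Mixed norm extension theorems and best constants for paraboloids over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B05, 11T23, 14C17}

\begin{document}
\begin{abstract}
Koh, Pham, and Vinh proved an $L^2\to L^{(2d+4)/d}$ extension estimate for the paraboloid in $\F^d$ when $d=4k+3\ge 7$ and $q\equiv 3 \bmod 4$. We strengthen it in two directions. First, for all $d\ge4$ and $1\le p\le 2$, we find the exact range of the mixed norm estimates $L^p\to L^u_tL^r_x$, and show that they all hold with constant $2$. In the above case the endpoint is $L^2\to L^2_tL^{(2d+2)/(d-1)}_x$, which implies the conjectured exponent $(2d+6)/(d+1)$. Second, for $q$ larger than an absolute constant, we find the best constant and all maximizers in the Koh--Pham--Vinh estimate, and at every exponent down to within $O(1/(d^2\log q))$ of the conjectured one. At the conjectured exponent itself, the characters are the maximizers if $d/q$ is large, and are not maximizers if $d/q$ is small.
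\end{abstract}
\maketitle

\section{Introduction}
\subsection{Extension theorems for paraboloids}
The extension problem in $\mathbb R^d$ asks when the inverse Fourier transform of an $L^p$ density on a curved surface belongs to $L^r$. For the paraboloid this transform solves the Schr\"odinger equation, and the $L^2$ theory has two classical refinements: estimates with different exponents in space and time \cite{KT}, and the search for best constants \cite{Fo}. We study both over finite fields, where the extension problem was posed by Mockenhaupt and Tao \cite{MT}.

We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$. The constant may depend on the dimension only when we write $\ll_d$.

Let $q$ be an odd prime power, let $\chi$ be a non-trivial additive character of $\F$, and put $n=d-1$. We identify functions on the paraboloid
\[P=\{(\xi,\xi\cdot\xi)\colon \xi\in\F^n\}\subset\F^d\]
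with functions on $\F^n$. Their norms and inner products refer to the normalized counting measure $d\sigma$, while norms on $\F^d$ refer to counting measure. The extension operator is
\[\E f(x,t)=(fd\sigma)^\vee(x,t)=q^{-n}\sum_{\xi\in\F^n}f(\xi)\chi(x\cdot\xi+t\,\xi\cdot\xi),\]
and $R_P^*(p\to r)$ is its norm from $L^p$ to $L^r$.

For $y=(x,t)$ we have $\E f(y)=\langle f,\chi_y\rangle$, where $\chi_y(\xi)=\chi(-x\cdot\xi-t\,\xi\cdot\xi)$. We call the $\chi_y$ \emph{characters}. Those with a given $t$ form an orthonormal basis, so
\begin{equation}\label{planch}
\sum_{x\in\F^n}|\E f(x,t)|^2=\|f\|_2^2\qquad(t\in\F).
\end{equation}
The evaluation of Gauss sums gives
\begin{equation}\label{gauss}
|\langle\chi_{(x,t)},\chi_{(x',t')}\rangle|=q^{-n/2}\qquad(t\ne t').
\end{equation}

Let $m$ be the largest dimension of a totally isotropic subspace of $\F^n$, and set
\[e=n-2m,\qquad \nu=n-m,\qquad r_2=2+\frac2\nu.\]
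The classification of quadratic forms leaves three cases.
\begin{enumerate}
\item[(A)] If $d\equiv q\equiv3\bmod4$, then $e=2$, $\nu=\frac{d+1}2$, and $r_2=\frac{2d+6}{d+1}$.
\item[(B)] If $d$ is even, then $e=1$, $\nu=\frac d2$, and $r_2=\frac{2d+4}{d}$.
\item[(C)] Otherwise $e=0$, $\nu=\frac{d-1}2$, and $r_2=\frac{2d+2}{d-1}$.
\end{enumerate}
A uniform $L^2\to L^r$ estimate requires $r\ge r_2$. In case (C), the estimate at $r_2$ is the Stein--Tomas theorem of \cite{MT}. In case (B), it is due to Mockenhaupt and Tao for $d=2$, Rudnev and Shkredov \cite{RS} for $d=4$, Lewko \cite{Le1} for $d=6$, and Iosevich, Koh, and Lewko \cite{IKL} for $d\ge8$. Case (A) is the subject of the following conjecture, see \cite{MT,Ko,KPV}.

\begin{conjecture}\label{conj}
In case (A), $R_P^*\big(2\to\frac{2d+6}{d+1}\big)\ll_d1$.
\end{conjecture}

For $d=3$, Lewko reached $r>32/9$ in general fields and $r>10/3$ in prime fields, see \cite{Le1,Le2} and also \cite{MX}. For $d\ge7$, Koh \cite{Ko} obtained $r>\frac{6d+10}{3d-1}$. The best exponent that we know of in the literature is the following one.

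\begin{theorem}[Koh, Pham, and Vinh \cite{KPV}]\label{kpv}
In case (A) with $d\ge7$, we have $R_P^*\big(2\to\frac{2d+4}{d}\big)\ll_d1$.
\end{theorem}

\subsubsection{\textbf{Mixed norm estimates}}
Let $R_P^*(p\to u,r)$ be the norm of $\E$ from $L^p$ to the space with norm
\[\|F\|_{L^u_tL^r_x}=\Big(\sum_{t\in\F}\Big(\sum_{x\in\F^n}|F(x,t)|^r\Big)^{u/r}\Big)^{1/u},\]
with the usual meaning for infinite exponents. Our first theorem gives the whole range for $p\le2$, including the analogue of the endpoint of Keel and Tao \cite{KT}.

\begin{theorem}\label{mixed}
Let $d\ge4$, $1\le p\le2$, and $1\le u,r\le\infty$. If
\begin{equation}\label{range}
\frac1u\le\frac1{p'}\qquad\text{and}\qquad\frac1u+\frac\nu r\le\frac\nu{p'},
\end{equation}
then $R_P^*(p\to u,r)\le2$. Otherwise $R_P^*(p\to u,r)\ge q^\epsilon$ for some $\epsilon=\epsilon(\nu,p,u,r)>0$.
\end{theorem}

\begin{corollary}\label{cor1}
If $d=4k+3\ge7$ and $q\equiv3\bmod4$, then
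\[\|\E f\|_{L^2_tL_x^{(2d+2)/(d-1)}}\le2\|f\|_2\qquad\text{and}\qquad R_P^*\Big(2\to\frac{2d+6}{d+1}\Big)\le2.\]
\end{corollary}

Thus the Stein--Tomas estimate remains true when the exponent in $t$ is lowered to $2$. This endpoint implies Conjecture \ref{conj} by \eqref{planch} and H\"older's inequality. Applied to functions supported on a sphere in $\F^n$, it also gives the sharp spherical estimate $L^2\to L^{(2n+4)/n}$ for these $n$ and $q$. That estimate was proved for non-zero radii in all even dimensions by Pham and Xue \cite{PX}.

\subsubsection{\textbf{Best constants}}
Gonz\'alez-Riquelme and Oliveira e Silva \cite{GO} began the study of best constants over finite fields. They showed that constant functions are maximizers for $P$ when $(d,r)=(2,6)$ or $(3,4)$. Other varieties have since been treated at even integer exponents, see \cite{Ro} and its references.

Testing on a character gives
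\begin{equation}\label{lower}
R_P^*(2\to r)\ge\big(1+(q-1)q^{-(d-1)(r-2)/2}\big)^{1/r}.
\end{equation}
Our second theorem decides when equality holds, up to the value of one absolute constant.

\begin{theorem}\label{best}
There is an absolute constant $C$ with the following property. Suppose that we are in case (A) or (B), and that $d\ge4$, $q\ge C$, and $r_2\le r<\infty$.
\begin{enumerate}
\item If $r\ge r_2+\frac{C}{d^2\log q}$ or $d\ge Cq$, then equality holds in \eqref{lower}, and the maximizers are exactly the non-zero multiples of characters.
\item If $r\le r_2+\frac1{Cd^2\log q}$ and $q\ge Cd$, then \eqref{lower} is strict.
\end{enumerate}
\end{theorem}

In case (A) we have $\frac{2d+4}d-r_2=\frac4{d(d+1)}$, so we obtain the sharp form of Theorem \ref{kpv}.

\begin{corollary}
Let $d=4k+3\ge7$, and let $q\equiv3\bmod4$ exceed an absolute constant. Then
\[R_P^*\Big(2\to\frac{2d+4}d\Big)=\big(1+(q-1)q^{-2+2/d}\big)^{\frac d{2d+4}},\]
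and only multiples of characters attain this norm.
\end{corollary}

\subsection{The main estimate}
Both theorems come from one inequality for the distribution of $|\E f|^2$. Put $\kappa=(1+q^{-1})q^{-m}$ in case (A) and $\kappa=2q^{-m}$ in case (B).

\begin{theorem}\label{key}
In case (A) or (B) with $d\ge4$, let $\|f\|_2=1$ and $\rho=|\E f|^2$. Then
\[\sum_{y\in\F^d}\rho(y)\Big(\frac{\rho(y)}{\kappa+\rho(y)}\Big)^{1/e}\le2.\]
\end{theorem}

The proof replaces the additive energy bounds of \cite{KPV} by a bound for the mass of $\rho$ on an algebraic surface in three dimensions, linear in the degree. That bound comes from the Hodge index theorem, whose use for character sums goes back to Weil and to Mattuck and Tate \cite{MaT}. We combine it with Dvir's polynomial method \cite{Dv}, in the form with multiplicities of \cite{DKSS}. To reach higher dimensions we average over isotropic subspaces, as Pham, Shen, and Xue \cite{PSX} did for distance sets. Operator concavity is then what makes Theorem \ref{best} uniform in $d$.

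We do not settle the range of Theorem \ref{mixed} for $d\le3$ or $p>2$. Nor do we find the best constant for small $q$, in the situation of Theorem \ref{best}(2), or between the two regimes of that theorem.

Section \ref{s2} contains the three-dimensional bounds. Theorem \ref{key} is proved in Section \ref{s3}, the positive part of Theorem \ref{mixed} in Section \ref{s4}, and Theorem \ref{best}(1) in Section \ref{s5}. The examples are in Section \ref{s6}.

\section{Weighted bounds in three dimensions}\label{s2}
In this section $d=3$, $q\equiv3\bmod4$, and $\kk$ is an algebraic closure of $\F$. Give the variables $x_1,x_2,t$ the weights $1,1,2$. For $0\ne g\in\kk[x_1,x_2,t]$ and $y\in\F^3$, let $o_y(g)$ be the least weight of a monomial in $g(y+\cdot)$. The ordinary total degree is denoted by $\deg g$.

\begin{theorem}\label{surface}
For every such $g$ and every $f$,
\[\sum_{y\in\F^3}o_y(g)|\E f(y)|^2\le2\deg(g)\|f\|_2^2.\]
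\end{theorem}

\begin{corollary}\label{weighted}
For every $w\colon\F^3\to[0,\infty)$, we have $\sum w|\E f|^2\le(4\sum w^3)^{1/3}\|f\|_2^2$.
\end{corollary}
\begin{proof}
Fix $q$ and $w\neq0$, and let $L\to\infty$. Requiring $o_y(g)\ge Lw(y)$ for all $y$ imposes $(1+o(1))L^3\sum w^3/12$ linear conditions. There are more than $D^3/6$ monomials of degree at most $D$. Hence there is a solution $g\ne0$ with $\deg g\le(1+o(1))L(\frac12\sum w^3)^{1/3}$. Apply Theorem \ref{surface} and divide by $L$.
\end{proof}

\subsection{An auxiliary variety}
We argue by induction on $\deg g$, constants being trivial. Expand the coefficients of $g$ in a basis of $\kk$ over $\F$, and replace $g$ by a non-zero component. This does not lower any $o_y$ or raise the degree. Also, both sides of Theorem \ref{surface} are additive under products of polynomials. We may therefore assume that $g$ has coefficients in $\F$ and is irreducible over $\kk$. For $g=t-t_0$ with $t_0\in\F$, the theorem is \eqref{planch}. So we assume that $t^q-t$ does not vanish identically on the surface $Z=\{g=0\}$.

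Choose $i\in\kk$ with $i^2=-1$, so that $i^q=-i$. Put $z_1=(x_1+ix_2)/2$ and $z_2=(x_1-ix_2)/2$. Identify $\xi\in\F^2$ with $\xi_1+i\xi_2$, and write $\bar\xi=\xi^q$. The phase in $\E f$ becomes
\[\Phi_\xi=\bar\xi z_1+\xi z_2+\xi\bar\xi t.\]
Let $X\subset\mathbb A^7$ be defined over $\kk$ by
\begin{equation}\label{X}
t^q-t=s^2,\qquad z_2^q-z_1=sa,\qquad z_1^q-z_2=sb,\qquad c^q-c=ab.
\end{equation}
The projection $\pi=(s,a,b)\colon X\to\mathbb A^3$ is finite, and it is \'etale by the Jacobian criterion. The functions
\[\ell_\xi=c+\Phi_\xi,\qquad a_\xi=a+\xi s,\qquad b_\xi=b+\bar\xi s\]
satisfy
\begin{equation}\label{AS}
\ell_\xi^q-\ell_\xi=a_\xi b_\xi.
\end{equation}
For $h=(\xi,j)\in\F^2\times\F$, set
\begin{equation}\label{phi}
\phi_h=\frac{\ell_\xi-j}{a_\xi}=\frac{b_\xi}{(\ell_\xi-j)^{q-1}-1}.
\end{equation}
The first numerator and the second denominator have no common zero, so $\phi_h$ is a morphism $X\to\mathbb P^1$.

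Let $\Sigma\subset X$ be given by $g=0$ and $s\ne0$. It is finite and \'etale over $Z\cap\{t^q\ne t\}$. Hence it is reduced, and each irreducible component has a function field of the form $F=\kk(Z)(s,c)$. For $\phi,\psi\in F$, let $[\phi,\psi]_F=[F:\kk(\phi,\psi)]$ if $\phi,\psi$ are algebraically independent over $\kk$, and $[\phi,\psi]_F=0$ otherwise. Summing over the components of $\Sigma$, define
\[G(h,h')=\sum_F[\phi_h,\phi_{h'}]_F.\]
We show that $G$ is negative semidefinite on a large subspace, and then compute it.

\subsection{Negativity}
We use the following standard facts, see \cite{Li} and \cite[Chapter V]{Ha}. Given finitely many elements of $F$, there is a smooth projective surface with function field $F$ on which they all define morphisms to $\mathbb P^1$. Their pole divisors then satisfy $(\phi)_\infty\cdot(\psi)_\infty=[\phi,\psi]_F$. The Hodge index theorem says that real divisors with $H^2>0$ and $\mathcal D\cdot H=0$ satisfy $\mathcal D^2\le0$.

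\begin{lemma}\label{neg}
If $\alpha_h\in\mathbb C$ and $\sum_j\alpha_{(\xi,j)}=0$ for every $\xi$, then $\sum_{h,h'}\alpha_h\overline{\alpha_{h'}}G(h,h')\le0$.
\end{lemma}
\begin{proof}
Fix $F$. It is the splitting field over $\kk(Z)$ of
\[\big(T^2-(t^q-t)\big)\Big(T^q-T-\frac{(z_2^q-z_1)(z_1^q-z_2)}{t^q-t}\Big).\]
Since $g$ is defined over $\F$, there is an automorphism of $\kk(Z)$ that fixes $x_1,x_2,t$ and raises constants to the power $q$. It exchanges $z_1$ and $z_2$, so it fixes this polynomial and extends to $F$. The extension sends $s$ to $\pm s$, and $c$ to $c+c_0$ with $c_0\in\F$. Let $\tau$ be its $q$-th iterate. Then $\tau c=c$. As $q$ is odd, $\tau$ still exchanges $z_1$ with $z_2$ and $\xi$ with $\bar\xi$. Thus
\[\tau\ell_\xi=\ell_\xi,\qquad\tau a_\xi=\pm b_\xi.\]
If one of $a_\xi,b_\xi$ were zero in $F$, both would be, and $F$ would be algebraic over $\kk(s)$. So both are non-zero, and so is each $\ell_\xi-j$ by \eqref{AS}.

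Put $\phi'_h=(\ell_\xi-j)/b_\xi=\pm\tau\phi_h$. Take a surface on which $x_1,x_2,t$ and all $\phi_h,\phi_h'$ are morphisms, and let $H=(x_1)_\infty+(x_2)_\infty+(t)_\infty$. Then $H^2>0$. Because $\tau$ preserves $[\cdot,\cdot]_F$ and fixes $x_1,x_2,t$,
\begin{equation}\label{sym}
(\phi_h)_\infty\cdot H=(\phi'_h)_\infty\cdot H.
\end{equation}

We claim that the divisor $(\phi_h)_\infty+(\phi_h')_\infty+(\ell_\xi-j)_0$ is independent of $j$. Consider its coefficient at a prime divisor with valuation $v$. If $v(\ell_\xi)<0$, no term depends on $j$. If $v(\ell_\xi-j)=0$, the coefficient is $v(a_\xi)_++v(b_\xi)_+$. If $v(\ell_\xi-j)>0$, then $v(\ell_\xi-j)=v(a_\xi)+v(b_\xi)$ by \eqref{AS}, and the coefficient is
\[(-v(b_\xi))_++(-v(a_\xi))_++v(a_\xi)+v(b_\xi)=v(a_\xi)_++v(b_\xi)_+\]
again. This proves the claim.

The zero divisor $(\ell_\xi-j)_0$ is linearly equivalent to $(\ell_\xi)_\infty$. By the claim and \eqref{sym}, $(\phi_h)_\infty\cdot H$ is independent of $j$. Hence $\sum_h\alpha_h(\phi_h)_\infty$ is orthogonal to $H$. Apply the Hodge index theorem to its real and imaginary parts, and sum over $F$.
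\end{proof}

\subsection{Computing the degrees}
\begin{lemma}\label{degree}
There are numbers $C(\xi,\eta)$ and $D_\xi\le2\deg g$ such that, for $h=(\xi,j)$ and $h'=(\eta,j')$,
\[G(h,h')=C(\xi,\eta)+\sum_{\substack{y\in\F^3\\ \Phi_\xi(y)-j=\Phi_\eta(y)-j'}}o_y(g)-q^2D_\xi1_{h=h'}.\]
\end{lemma}
\begin{proof}
Let $D_\xi$ be the degree of $g$ in the variables $(z_1+\xi t,z_2+\bar\xi t,t)$ with weights $(1,1,2)$. Clearly $D_\xi\le2\deg g$. Let $\Delta$ be the degree of $g$ in $(z_1,z_2,t)$ with weights $(q,2,2)$. Put
\[(N,D)=\begin{cases}(q^3,D_\xi)&\text{if }\xi=\eta,\\(q^3-q^2,\Delta)&\text{if }\xi\ne\eta,\end{cases}\qquad C(\xi,\eta)=\frac{ND}q-\sum_{y\in\F^3}o_y(g).\]
For $h=h'$ both sides of the formula vanish, so assume $h\ne h'$.

Let $\lambda,\mu$ be indeterminates. Over an algebraic closure of $\kk(\lambda,\mu)$, let $\Gamma\subset X$ be the fibre of $(\phi_h,\phi_{h'})$ at $(\lambda,\mu)$. Its intersection with $\Sigma$ is the geometric generic fibre of $\Sigma\to\mathbb P^1\times\mathbb P^1$. Thus $G(h,h')$ is the length of the zero scheme of $g$ on $\Gamma\cap\{s\ne0\}$.

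By \eqref{phi}, the equations of $\Gamma$ are
\begin{align}
\ell_\xi-\lambda a_\xi&=j,&\ell_\eta-\mu a_\eta&=j',\label{f1}\\
b_\xi&=\lambda^qa_\xi^{q-1}-\lambda,&b_\eta&=\mu^qa_\eta^{q-1}-\mu.\label{f2}
\end{align}
Equations \eqref{f2} define a subscheme $\Gamma_0\subset\mathbb A^3$. By \eqref{AS}, the left sides of \eqref{f1} equal their own $q$-th powers on $\pi^{-1}(\Gamma_0)$. So $\Gamma$ is open and closed in $\pi^{-1}(\Gamma_0)$. Eliminating $b$ identifies $\Gamma_0$ with the plane curve
\begin{equation}\label{plane}
\lambda^q(a+\xi s)^{q-1}-\mu^q(a+\eta s)^{q-1}-(\bar\xi-\bar\eta)s=\lambda-\mu.
\end{equation}
As an equation in $a$, this has leading coefficient $(\lambda-\mu)^q$. At $s=0$ it has the simple roots $k/(\lambda-\mu)$ with $k\in\F^*$. Consequently $\Gamma$ is a reduced curve, and $s\colon\Gamma\to\mathbb A^1$ is finite and is \'etale above $0$.

The length that we want can therefore be computed on the smooth completion of the normalization of $\Gamma$ \cite[Example 1.2.3]{Fu}. It is the number of poles of $g$ minus the number of its zeros above $s=0$, with multiplicities. To count them, we use the fact that a non-zero weighted homogeneous polynomial over $\kk$ does not vanish at $(A,B,\pm1)$ if $A,B$ are algebraically independent over $\kk$.

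\emph{Zeros above $s=0$.} At such a point, \eqref{X} shows that $y=(x_1,x_2,t)\in\F^3$, and \eqref{f1} gives
\[(\lambda-\mu)a=k(y):=(\Phi_\xi(y)-j)-(\Phi_\eta(y)-j').\]
There is no point above $y$ if $k(y)=0$. If $k(y)\ne0$ there is exactly one, with
\[a=A:=\frac{k(y)}{\lambda-\mu},\qquad b=B:=\lambda^qA^{q-1}-\lambda,\qquad c=j+\lambda A-\Phi_\xi(y).\]
So $s$ has $N$ simple zeros, and hence $N$ poles with multiplicity. Since $\lambda,\mu$ are algebraic over $\kk(A,B)$, the elements $A,B$ are algebraically independent. By \eqref{X},
\[z_1-z_1(y)=-As+O(s^2),\quad z_2-z_2(y)=-Bs+O(s^2),\quad t-t(y)=-s^2+O(s^3)\]
as power series in $s$. Thus $g$ vanishes at this point to order exactly $o_y(g)$.

\emph{Poles.} Fix a pole of $s$, with absolute value $|\cdot|$, and adjoin $\varpi$ with $\varpi^q=s$. An arrow denotes the value at this point. We show that $|g|=|\varpi|^D$.

\textbf{Case 1:} $\xi=\eta$. By \eqref{f1} and \eqref{f2}, $a_\xi=A$ and $b_\xi=B$ are constant, with $A,B$ as above. The functions $Z_1=z_1+\xi t$ and $Z_2=z_2+\bar\xi t$ satisfy $Z_1^q-Z_2=Bs$ and $Z_2^q-Z_1=As$. Hence $\max(|Z_1|,|Z_2|)=|\varpi|$, and
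\[(Z_1/\varpi,\ Z_2/\varpi,\ t/\varpi^2)\to(B^{1/q},A^{1/q},1).\]
This gives $|g|=|\varpi|^{D_\xi}$.

\textbf{Case 2:} $\xi\ne\eta$. Since $q\ge3$, equations \eqref{plane} and \eqref{f2} give $a/s\to A$ and $b/s^{q-1}\to B$ for some $A,B$ with
\[B=\lambda^q(A+\xi)^{q-1}=\mu^q(A+\eta)^{q-1}.\]
Here $B\ne0$ because $\xi\ne\eta$. So $\lambda,\mu$ are again algebraic over $\kk(A,B)$, and $A,B$ are algebraically independent. From \eqref{X} we get $\max(|z_1|,|z_2|)=|s|$, and then
\[(z_1/\varpi^q,\ z_2/\varpi^2,\ t/\varpi^2)\to(B^{1/q},A^{1/q},1).\]
This gives $|g|=|\varpi|^\Delta$.

In both cases $g$ has $ND/q$ poles. Hence $G(h,h')=ND/q-\sum_{k(y)\ne0}o_y(g)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Take $\alpha_{(\xi,j)}=f(\xi)\chi(j)$ in Lemma \ref{neg}, and insert Lemma \ref{degree}. The terms $C(\xi,\eta)$ cancel on summing over $j$, and we are left with
\[q\sum_yo_y(g)\Big|\sum_\xi f(\xi)\chi(\Phi_\xi(y))\Big|^2\le q^3\sum_\xi D_\xi|f(\xi)|^2.\]
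Divide by $q^5$ and use $D_\xi\le2\deg g$.
\end{proof}

\section{Passing to higher dimensions (Theorem \ref{key})}\label{s3}
Let $W\subset\F^n$ be totally isotropic of dimension $m$. Choose coordinates $x=(x',x'',v)\in\F^m\times\F^m\times\F^e$ in which $W=\{(x',0,0)\}$ and
\[(x',x'',v)\cdot(\xi',\xi'',\eta)=x'\cdot\xi''+x''\cdot\xi'+B_0(v,\eta).\]
Here $B_0$ is the dot product of $\F^2$ in case (A), and a non-zero multiple of $v\eta$ in case (B). Note that $W^\perp=\{x''=0\}$.

Let $\E_0$ be the extension operator in dimension $e+1$ formed with $B_0$. For $w\ge0$ it satisfies
\begin{equation}\label{base}
\sum w|\E_0f|^2\le\Big(2^e\sum w^{e+1}\Big)^{1/(e+1)}\|f\|_2^2.
\end{equation}
For $e=2$ this is Corollary \ref{weighted}. For $e=1$ it follows from the bound $\|\E_0f\|_4^4\le2\|f\|_2^4$ of \cite{MT}, which holds because $\eta_1+\eta_2$ and $\eta_1^2+\eta_2^2$ determine $\{\eta_1,\eta_2\}$.

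From now on $d\ge4$, $\|f\|_2=1$, and $\rho=|\E f|^2$. For $U\subset\F^n$, write $\rho(U,t)=\sum_{x\in U}\rho(x,t)$.

\begin{lemma}\label{coset}
For every $w\colon\F^d\to[0,\infty)$,
\[\Big(\sum w\rho\Big)^{e+1}\le2^e\sum_{x,t}w(x,t)^{e+1}\rho(x+W^\perp,t).\]
\end{lemma}
\begin{proof}
For $\beta,\gamma\in\F^m$, put
\[f_{\beta,\gamma}(\eta)=q^{-m}\sum_{\xi'}f(\xi',\beta,\eta)\chi(\gamma\cdot\xi'),\qquad p_{\beta,\gamma}=q^{-m}\|f_{\beta,\gamma}\|_2^2.\]
Then $\E f(x,t)=q^{-m}\sum_\beta\chi(x'\cdot\beta)\,\E_0f_{\beta,x''+2t\beta}(v,t)$, and so
\[\sum_{x'}\rho(x',x'',v,t)=q^{-m}\sum_\beta|\E_0f_{\beta,x''+2t\beta}(v,t)|^2.\]
Summing over $v$ gives $\rho(x+W^\perp,t)=\sum_\beta p_{\beta,x''+2t\beta}$. Summing over $x''$ as well gives $\sum p_{\beta,\gamma}=1$.

Let $w^*(x'',v,t)=\max_{x'}w(x',x'',v,t)$. By \eqref{base},
\[\sum w\rho\le\sum_{\beta,\gamma}p_{\beta,\gamma}\Big(2^e\sum_{v,t}w^*(\gamma-2t\beta,v,t)^{e+1}\Big)^{1/(e+1)}.\]
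Jensen's inequality now yields
\[\Big(\sum w\rho\Big)^{e+1}\le2^e\sum_{x'',v,t}w^*(x'',v,t)^{e+1}\sum_\beta p_{\beta,x''+2t\beta}.\]
Finally, $(w^*)^{e+1}\le\sum_{x'}w^{e+1}$.
\end{proof}

\begin{lemma}\label{random}
If $W$ is chosen uniformly at random and $x\ne0$, then $x\in W^\perp$ with probability at most $\kappa$.
\end{lemma}
\begin{proof}
By Witt's theorem, the orthogonal group acts transitively on the subspaces $W$, and on $\mathcal O=\{z\ne0\colon z\cdot z=x\cdot x\}$. So the probability equals $|\mathcal O\cap W^\perp|/|\mathcal O|$ for any fixed $W$. The form $B_0(v,v)$ takes each value at most $M$ times, where $M=q+1$ in case (A) and $M=2$ in case (B). Hence $|\mathcal O\cap W^\perp|\le Mq^m$. On the other hand, $|\mathcal O\setminus W^\perp|=(q^m-1)q^{m+e-1}$. Since $M\ge q^{e-1}$, the probability is at most
\[\frac M{M+(q^m-1)q^{e-1}}\le Mq^{1-e-m}=\kappa.\qedhere\]
\end{proof}

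\begin{proof}[Proof of Theorem \ref{key}]
By Lemma \ref{random} and \eqref{planch}, the mean of $\rho(x+W^\perp,t)$ over $W$ is at most $\kappa+\rho(x,t)$. Averaging Lemma \ref{coset}, we obtain
\[\Big(\sum w\rho\Big)^{e+1}\le2^e\sum w^{e+1}(\kappa+\rho).\]
For $w=(\rho/(\kappa+\rho))^{1/e}$, the right side is $2^e\sum w\rho$. Thus $\sum w\rho\le2$.
\end{proof}

\section{Mixed norm extension theorems (Theorem \ref{mixed})}\label{s4}
We first record a consequence of \eqref{gauss}. For $S\subset\F^d$,
\begin{equation}\label{gram}
\Big\|\sum_{y\in S}c_y\chi_y\Big\|_2^2\le\sum_{y\in S}|c_y|^2+q^{-n/2}\Big(\sum_{y\in S}|c_y|\Big)^2.
\end{equation}
By the Cauchy--Schwarz inequality and duality,
\begin{equation}\label{ST}
\sum_{y\in S}\rho(y)\le1+q^{-n/2}|S|.
\end{equation}

The triples $(1/p',1/u,1/r)$ satisfying \eqref{range} with equality in the second condition form a triangle with vertices
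\[(0,0,0),\qquad\Big(\frac12,0,\frac12\Big),\qquad\Big(\frac12,\frac12,\frac{\nu-1}{2\nu}\Big).\]
At the first two vertices the norm of $\E$ is $1$. The Riesz--Thorin theorem holds for mixed norms \cite{BP}, and increasing $r$ does not increase the norm. So only the third vertex needs proof. With $\rho_t=\rho(\cdot,t)$ and $\nu'=\nu/(\nu-1)$, we must show that
\begin{equation}\label{goal}
\sum_t\|\rho_t\|_{\nu'}\le4.
\end{equation}
We split $\rho=\rho'+\rho''$ into non-negative parts and use $\sum_t\|\rho_t'\|_{\nu'}\le\sum\rho'$.

\textbf{Cases (A) and (B).} Let $w=(\rho/(\kappa+\rho))^{1/e}$ and $\rho'=w\rho$. By Theorem \ref{key}, $\sum\rho'\le2$. Also $\rho''\le(1-w^e)\rho=\kappa w^e$, so
\[\sum(\rho'')^{1+1/e}\le\kappa^{1/e}\sum w\rho\le2\kappa^{1/e}.\]
Since $\nu=m+e\ge e+1$ and $\|\rho_t''\|_1\le1$, H\"older's inequality in $x$ and then in $t$ gives
\[\sum_t\|\rho''_t\|_{\nu'}\le\sum_t\Big(\sum_x(\rho_t'')^{1+1/e}\Big)^{e/\nu}\le q^{1-e/\nu}(2\kappa^{1/e})^{e/\nu}=(2^e\kappa q^m)^{1/\nu}.\]
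This is at most $(16/3)^{1/4}<2$ in case (A), and at most $4^{1/2}=2$ in case (B).

\textbf{Case (C).} Here $\nu=m=n/2$. Let $\rho''=\min(\rho,q^{-m})$. Applying \eqref{ST} to $S=\{\rho>q^{-m}\}$ gives $\sum\rho'\le1$. Moreover $\|\rho_t''\|_{\nu'}\le\|\rho_t''\|_\infty^{1/\nu}\le q^{-1}$ for each $t$.

So \eqref{goal} holds in all cases. The necessity of \eqref{range} is Lemma \ref{ex1} below. \qed

\section{Best constants (Theorem \ref{best})}\label{s5}
We are now in case (A) or (B). Since $d\ge4$, we have $\nu\ge2e$ and $m/\nu\ge1/2$. Write $r=2+2\theta$ with $\theta\ge1/\nu$, and
\[\Lambda_0(\theta)=\|\E1\|_r^r=1+(q-1)q^{-n\theta}.\]
We will often use the bounds
\begin{equation}\label{small}
q^{1-\nu\theta}\le1,\qquad q^{1-n\theta}\le q^{-m\theta}\le q^{-1/2}.
\end{equation}
Our first lemma bounds $\|\E f\|_r^r=\sum\rho^{1+\theta}$ when $f$ is far from every character. The second treats maximizers close to a character. As $\theta$ can be of order $1/d$, every error term has to carry a factor $\theta$.

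We need two facts about positive operators in finite dimensions, valid for $0<\theta\le1$; see \cite[Chapter V]{Bh} and \cite{HP}. First, $0\le A\le B$ implies $A^\theta\le B^\theta$. Second, if $\varphi(b)$ is a non-negative combination of $b^\theta$ and $-b^{-\theta}$, then
\begin{equation}\label{jensen}
\sum_k\varphi(b_k)M_k\le\varphi\Big(\sum_kb_kM_k\Big)\quad\text{whenever }b_k>0,\ M_k\ge0,\ \sum_kM_k=I.
\end{equation}

\begin{lemma}\label{far}
There are absolute constants $C_0,q_0>1$ such that, if $q\ge q_0$, $\frac1\nu\le\theta\le\frac3{4e}$, and $\|\rho\|_\infty\le\frac{80}{81}$, then
\[\sum\rho^{1+\theta}\le\max\{\Lambda_0(\theta),\,C_0^\theta q^{1-\nu\theta}\}-\frac\theta{100}.\]
\end{lemma}
\begin{proof}
Let $J$ be a large absolute constant, and assume $q\ge4J^2$. Set
\[\tau_0=J^{-1}q^{-m},\qquad\tau_1=Jq^{-\nu},\qquad\varphi(b)=b^\theta-(q^nb)^{-\theta}.\]
Then $\tau_1\le\tau_0$ and $\tau_0\tau_1=q^{-n}$. Put $S=\{\rho>\tau_0\}$ and $\tilde\rho=\min(\rho,\tau_1,q^{-n}/\rho)$. Checking the three ranges cut out by $\tau_1$ and $\tau_0$, we find
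\begin{equation}\label{split}
\rho^\theta=\big(\min(\rho,\tau_0)^\theta-\tau_1^\theta\big)_++\big(\varphi(\rho)-\varphi(\tau_0)\big)1_S+\tilde\rho^{\,\theta}.
\end{equation}
Multiplying by $\rho$ and summing gives $\sum\rho^{1+\theta}=T_1+T_2+T_3$.

\emph{The term $T_1$.} For $\tau\le q^{-m}$, Theorem \ref{key} gives $\sum_{\rho>\tau}\rho\le6(q^m\tau)^{-1/e}$. Since $1/e-\theta\ge1/8$,
\[T_1\le6\theta\int_{\tau_1}^{\tau_0}(q^m\tau)^{-1/e}\tau^{\theta-1}\,d\tau\le48\,\theta J^{\theta-1/e}q^{1-\nu\theta}\le48\,\theta J^{-1/8}.\]

\emph{The term $T_2$.} We have $q^{-n/2}/\tau_0=Jq^{-e/2}\le1/2$ and $|S|\le\tau_0^{-1}\sum_S\rho$. So \eqref{ST} gives $\sum_S\rho\le2$. For $y\in S$, put
\[\omega_y=\frac{\rho(y)}{\rho(y)+2q^{-n/2}}.\]
By Cauchy--Schwarz, the right side of \eqref{gram} is at most $\sum_S|c_y|^2/\omega_y$. By duality, $\sum_S\omega_y\Pi_y\le I$, where $\Pi_y$ is the orthogonal projection onto $\mathbb C\chi_y$. Hence the operator
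\[B=\tau_0I+\sum_{y\in S}\omega_y(\rho(y)-\tau_0)\Pi_y\]
has its spectrum in $[\tau_0,80/81]$. Apply \eqref{jensen} to the operators $\omega_y\Pi_y$ and $I-\sum_S\omega_y\Pi_y$, with the numbers $\rho(y)$ and $\tau_0$. As $\langle\Pi_yf,f\rangle=\rho(y)$ and $\varphi(\tau_0)\ge0$, we get
\[\sum_{y\in S}\omega_y\big(\varphi(\rho(y))-\varphi(\tau_0)\big)\rho(y)\le\langle\varphi(B)f,f\rangle.\]
Since $\varphi$ is concave,
\[(1-\omega_y)\big(\varphi(\rho(y))-\varphi(\tau_0)\big)\le2q^{-n/2}\varphi'(\tau_0)\le4\theta Jq^{-1/2}.\]
Therefore $T_2\le\langle\varphi(B)f,f\rangle+8\theta Jq^{-1/2}$.

\emph{The term $T_3$.} Fix $t$. Let $A_t=\sum_x\tilde\rho(x,t)\Pi_{(x,t)}$, and let $S_t$ be the part of $S$ at height $t$. Then
\[B\le\tau_0I+\sum_{y\in S_t}\rho(y)\Pi_y+\sum_{y\in S\setminus S_t}\rho(y)\Pi_y.\]
Multiply on the left and right by $A_t^{1/2}$. The first two terms become diagonal in the basis $\chi_{(x,t)}$, each with entries at most $q^{-n}$. By \eqref{planch} and \eqref{gauss}, the third becomes a positive operator of trace at most $2q^{-n}$. Thus $\|A_t^{1/2}BA_t^{1/2}\|\le4q^{-n}$, which means that $A_t\le4(q^nB)^{-1}$. It follows that
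\[T_3=\sum_t\langle A_t^\theta f,f\rangle\le4^\theta q\,\langle(q^nB)^{-\theta}f,f\rangle.\]

Adding the three bounds, we obtain
\[\sum\rho^{1+\theta}\le\langle\Psi(B)f,f\rangle+O\big(\theta J^{-1/8}+\theta Jq^{-1/2}\big),\]
where $\Psi(b)=b^\theta+(4^\theta q-1)(q^nb)^{-\theta}$. This is a convex function of $\log b$, so its maximum on $[\tau_0,80/81]$ is attained at an endpoint. By \eqref{small},
\begin{align*}
\Psi(80/81)&\le\Lambda_0(\theta)-\theta/81+O(\theta q^{-1/2}),\\
\Psi(\tau_0)&=(4J)^\theta q^{1-\nu\theta}+\tau_0^\theta-\tau_1^\theta\le(4J)^\theta q^{1-\nu\theta}+2\theta q^{-1/2}\log q.
\end{align*}
Take $C_0=8J$, and let $M\ge1$ be the maximum in the statement. Then $(4J)^\theta q^{1-\nu\theta}\le2^{-\theta}M\le M-\theta/2$. The lemma follows on choosing first $J$ and then $q_0$ large enough.
\end{proof}

\begin{lemma}\label{near}
Let $q$ exceed a suitable absolute constant, and let $\theta\ge1/\nu$. If $f$ is a maximizer for $R_P^*(2\to r)$ and $\|\rho\|_\infty\ge\frac{80}{81}$, then $f$ is a multiple of a character.
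\end{lemma}
\begin{proof}
Let $\Lambda=R_P^*(2\to r)^r\ge1$ and $\|\rho\|_\infty=1-\delta$, and suppose that $\delta>0$. Multiplying $f$ by a character translates $\E f$. So, after a change of phase, we may assume that
\[f=\sqrt{1-\delta}+\sqrt\delta\,h,\qquad\|h\|_2=1,\qquad\langle h,1\rangle=0.\]
Put $U=\sqrt{1-\delta}\,\E1$ and $V=\sqrt\delta\,\E h$. We have $r(r-1)/2\le\exp(3\theta)$ and $4\exp(3)<81$, so Taylor's formula gives
\[|U+V|^r\le|U|^r+r|U|^{r-2}\operatorname{Re}(\overline UV)+\big(81\max(|U|^2,|V|^2)\big)^\theta|V|^2.\]
The middle term sums to zero over each slice. Indeed, $UV=0$ when $t=0$, while for $t\ne0$ the modulus $|U|$ is constant and $\sum_x\overline UV=0$.

Let $\rho_h=|\E h|^2$ and $\tau=81q^{-n}$. At the origin $V=0$, and elsewhere $|U|^2\le q^{-n}$. Since $81\delta\le1$, the last term is at most
\[\delta\rho_h\max(\tau,\rho_h)^\theta\le\delta\rho_h^{1+\theta}+\delta\theta\tau^{1+\theta}.\]
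Here we used $b(\tau^\theta-b^\theta)\le\theta\tau^\theta b\log(\tau/b)\le\theta\tau^{1+\theta}$ for $0<b\le\tau$. Summing over the $q^{n+1}$ points, we arrive at
\[\Lambda\le(1-\delta)^{1+\theta}\Lambda+\delta\Lambda+81\,\delta\theta q\tau^\theta.\]
Now $(1-\delta)-(1-\delta)^{1+\theta}\ge\frac12\delta\min(\theta,1)$, so
\[1\le162\max(1,\theta)\,q\tau^\theta.\]
For $\theta\le1$, the right side is $O(q^{-1/2})$ by \eqref{small}. For $\theta\ge1$, it is at most $162q\tau=O(q^{-2})$. This is a contradiction for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{best}(1)]
We first check that, for $C$ large enough, either hypothesis implies
\begin{equation}\label{cond}
C_0^\theta q^{1-\nu\theta}\le\Lambda_0(\theta).
\end{equation}
Let $\epsilon=\log C_0/\log q\le1$. The left side of \eqref{cond} is at most $1$ when $\theta\ge1/(\nu-\epsilon)$. Since $1/(\nu-\epsilon)\le1/\nu+8\epsilon/d^2$, this covers the first hypothesis. If $d\ge Cq$, it remains to consider $\theta\le1/(\nu-1)$. Then the left side is at most $1+O(1/d)$. On the other hand $n\theta\le2+1/(\nu-1)$, so $\Lambda_0(\theta)\ge1+1/(4q)$. This proves \eqref{cond}.

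A maximizer $f$ with $\|f\|_2=1$ exists by compactness, and it satisfies $\sum\rho^{1+\theta}\ge\Lambda_0(\theta)$. Suppose that $\|\rho\|_\infty\le80/81$, and put $\theta_1=3/(4e)$. If $\theta\le\theta_1$, then Lemma \ref{far} and \eqref{cond} give a contradiction. If $\theta>\theta_1$, we apply Lemma \ref{far} with $\theta_1$. As $\nu\theta_1\ge3/2$, for large $q$ we get
\[\sum\rho^{1+\theta}\le\sum\rho^{1+\theta_1}\le1+q^{-1/2}-\frac{\theta_1}{100}<1,\]
again a contradiction. So Lemma \ref{near} applies, and $f$ is a multiple of a character. Every character gives the value $\Lambda_0(\theta)$, which completes the proof.
\end{proof}

\section{Constructions}\label{s6}
As before, $W\subset\F^n$ is totally isotropic of dimension $m$, so that $|W^\perp|=q^\nu$. The functions in this section are not normalized.

\subsection{Sharpness of Theorem \ref{mixed}}
\begin{lemma}\label{ex1}
We have $R_P^*(p\to u,r)\ge\max\big\{q^{\frac1u+\frac\nu r-\frac\nu{p'}},\ q^{\frac1u-\frac1{p'}}\big\}$.
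\end{lemma}
\begin{proof}
For $f=1_W$ we have $\|f\|_p=q^{-\nu/p}$ and $\E f(x,t)=q^{-\nu}1_{W^\perp}(x)$. This gives the first bound. Next, some sphere $\{\xi\cdot\xi=j\}$ has density $\alpha\ge1/q$ in $\F^n$. Its indicator function $f$ satisfies $\|f\|_p=\alpha^{1/p}$ and $|\E f(0,t)|=\alpha$ for all $t$. This gives the second bound.
\end{proof}

\subsection{Sharpness of Theorem \ref{best}}
\begin{lemma}\label{ex2}
In case (A) or (B), let $r=2+2\theta$ with $0<\theta\le1$. Then
\[R_P^*(2\to r)^r\ge\Big(1+\frac\theta8\Big)q^{1-\nu\theta}.\]
\end{lemma}
\begin{proof}
Choose $v\in W^\perp\setminus W$. By the maximality of $W$, we have $v\cdot v\ne0$. For $f=1_W+1_{W+v}$,
\[\|f\|_2^2=2q^{-\nu},\qquad\E f(x,t)=q^{-\nu}1_{W^\perp}(x)\big(1+\chi(x\cdot v+t\,v\cdot v)\big).\]
Hence $\|\E f\|_r^r/\|f\|_2^r$ is $q^{1-\nu\theta}$ times the mean of $Y^{1+\theta}$, where $Y=1+\operatorname{Re}\chi(j)$ and $j$ is uniform in $\F$. The variable $Y$ takes values in $(0,2]$ and has mean $1$ and variance $1/2$. On that interval the second derivative of $Y^{1+\theta}$ is at least $\theta/2$. Taylor's formula at $Y=1$ gives the result.
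\end{proof}

\begin{proof}[Proof of Theorem \ref{best}(2)]
The hypothesis on $r$ gives $1/\nu\le\theta\le1$ and $q^{1-\nu\theta}\ge1-1/(C\nu)$. By Lemma \ref{ex2}, $R_P^*(2\to r)^r\ge1+1/(16\nu)$ when $C$ is large. On the other hand, $q\ge C\nu$ implies
\[\Lambda_0(\theta)-1\le q^{-m/\nu}\le C^{-1/2}\nu^{-1+e/\nu}\le\frac3{\sqrt C\,\nu}.\]
For large $C$ this is less than $1/(16\nu)$, so \eqref{lower} is strict.
\end{proof}

\end{document}
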